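\documentclass[a4paper,11pt]{article}
\usepackage[margin=2.7cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\A}{\mathcal{A}}

\title{A nearly exponential lower bound for the size of a sweeping non-deterministic complement of an unambiguous automaton}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Raskin proved that the complement of the language of an $n$-state unambiguous finite automaton (1UFA) can require superpolynomially many states in a non-deterministic automaton. The lower bound has since been raised to $n^{\Omega(\log n)}$, while the upper bound is about $2^{n/2}$.

We construct $n$-state 1UFAs over a two-letter alphabet whose complements require non-deterministic automata with $2^{n^{1-o(1)}}$ states. This is optimal up to the $o(1)$ term, and it is impossible with one letter.

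The same bound holds when the automaton for the complement may sweep over its input any number of times.
\end{abstract}

\section{Introduction}

A non-deterministic finite automaton is unambiguous if no word has two accepting runs. Such automata share some good properties of deterministic automata and some of the succinctness of non-deterministic ones. Complementation is free for complete deterministic automata and exponentially expensive for non-deterministic ones. We study where unambiguous automata lie between these extremes.

A polynomial upper bound was conjectured in \cite{Col}. Raskin \cite{Ras} refuted the conjecture with $n$-state 1UFAs over a single letter whose complements need $n^{(\log\log\log n)^{\Omega(1)}}$ states, even in a one-way non-deterministic automaton (1NFA). For two letters, G\"o\"os, Kiefer and Yuan \cite{GKY} obtained $n^{\tilde\Omega(\log n)}$. Arenas, Broadrick, Liew and Van den Broeck \cite{ABLV} recently obtained $n^{\Omega(\log n)}$. These two results use communication complexity. Arguments based on a single cut of the input cannot give more than $n^{O(\log n)}$, by a theorem of Yannakakis \cite{Yan} that Pabbaraju \cite{Pab} has shown to be tight.

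In the other direction, Indzhev and Kiefer \cite{IK} proved that $O(\sqrt n\,2^{n/2})$ states always suffice. For a single letter, $n^{\log n+O(1)}$ states suffice \cite{Cze}, so any larger lower bound needs a second letter.

The complements in Raskin's example are recognized by small sweeping automata. For the complement of an arbitrary 1NFA, Kapoutsis \cite{Kap} proved an exponential lower bound against sweeping non-deterministic automata. A recent preprint \cite{OAI} gives an exponential bound for complementing two-way non-deterministic automata. Neither result requires the original automaton to be unambiguous.

In this paper we prove a lower bound of $2^{n^{1-o(1)}}$ for a non-deterministic complement of a two-letter 1UFA, and we show that sweeping does not help.

Several ingredients have earlier sources. Unambiguity is expressed through a graph on the states, as in \cite{IK}. Our attacks are analogues of certificates for the all-zero input of an unambiguous DNF (see \cite{Pab}), but we count only the variables that are in use at the same time. Our pumping argument resembles the cycle argument of \cite{Ras}. The passage to sweeping automata uses a form of the generic words of Sipser \cite{Sip} and Kapoutsis \cite{Kap}.

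\section{Basic definitions and the main result}

All logarithms are binary.

\begin{definition}
A \emph{transition system} over $\Sigma$ is a finite set of states $Q$ with a set of transitions $T\subseteq Q\times\Sigma\times Q$. A \emph{run} on a word is a path of transitions that spells it. A \emph{1NFA} $\A$ is a transition system with an initial state and a set of accepting states. Its language $L(\A)$ consists of the words having a run from the initial state to an accepting state. It is a \emph{1UFA} if every word has at most one such run.
\end{definition}

\begin{definition}
A \emph{swNFA} (sweeping non-deterministic automaton) reads its input between two endpoint markers. Each state is right-moving or left-moving. On a letter of the input, the automaton moves in the direction of its state and enters a state of the same kind. It may turn or accept only at the markers.
\end{definition}

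A 1NFA is a swNFA that makes a single sweep.

\begin{theorem}\label{main}
There is a constant $\gamma$ such that for every large enough $n$ there are a 1UFA $\A_n$ over $\{0,1\}$ with at most $n$ states, and words $x\notin L(\A_n)$ and $x'\in L(\A_n)$, with the following property. Every swNFA that accepts $x$ and has at most
\[
2^{n/\delta(n)}\quad\text{states, where}\quad\delta(n)=2^{\gamma(\log n)^{2/3}\log\log n}=n^{o(1)},
\]
also accepts $x'$. In particular, every 1NFA and every swNFA recognizing $\overline{L(\A_n)}$ has at least $2^{n^{1-o(1)}}$ states.
\end{theorem}

\section{Proof sketch}

We describe a hard word as a program that manipulates tokens. The tokens stand for states of the 1UFA, and they form a graph in which tokens that can be active together are adjacent. To stay unambiguous, we join two tokens only when they are not adjacent.

An edge can be removed by a \emph{test}: both tokens watch the parity of a certain letter, and they survive on opposite parities. In the hard word all parities are even. An automaton for the complement can protect a parity from pumping only by remembering it, and then we say that it \emph{attacks} the test. With fewer than $2^K$ states it can attack fewer than $K$ tests at a time. So we want a program with about $K$ tokens that no such attack can disconnect.

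The main tool is nesting. Suppose that disconnecting one program requires attacking $\alpha$ tests at once, and that another program requires $\beta$. We pause the first program at every step and run a fresh copy of the second. Disconnecting the first program and all the copies then requires attacking $\alpha+\beta$ tests at once.

To make two tokens $y$ and $z$ non-adjacent, we copy them into $y_1,y_2$ and $z_1,z_2$. We nest the separation of $(y_2,z_2)$ in that of $(y_1,z_1)$, and then the separation of $(y_2,z_1)$ in that of $(y_1,z_2)$. The first phase endangers only the copies of $y$, and the second only the copies of $z$. This gives a recursion in which the cost of an attack grows linearly with the depth.

The difficulty is that $y_1$ and $y_2$ are still adjacent, and merging them is the problem we started with. We have two partial substitutes. Merging into a clique of $K$ tokens is easy, but we can afford to store few such cliques. Merging into one token is available by induction, but only against weaker attacks. Applying the recursion three times, with different choices of substitutes, gives a program with $K^{1+o(1)}$ tokens.

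The graphs that occur have short vertex labels, so a single two-letter automaton can simulate the program and remain unambiguous on all words. Finally, a semigroup argument extends the bound from two simultaneous runs to any number of sweeps.

\section{Programs that withstand attacks}

\subsection{Moves, tests and routes}

A \emph{configuration} is a finite simple graph with linearly ordered vertices, called \emph{tokens}. We write $u\sim v$ for adjacency; adjacent tokens are distinct.

A \emph{move} from one configuration to another removes at most four tokens, inserts at most four new ones anywhere, and keeps the other tokens in their order. It comes with a relation $R$, which consists of the pairs $(u,u)$ for all kept tokens and of some pairs (removed token, inserted token). The move is \emph{legal} if, for all distinct pairs $(u,u'),(v,v')\in R$,
\begin{equation}\label{legal}
u=v\ \text{ or }\ u\sim v\quad\Longrightarrow\quad u'\sim v'.
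\end{equation}
It is legal to add edges, to delete a token, to create a token without a predecessor, and to relocate a token in the order. It is legal to \emph{copy} a token, replacing it by two adjacent tokens with its neighbours. It is also legal to \emph{join} two non-adjacent tokens into one token adjacent to all their neighbours.

A \emph{test} on adjacent tokens $(u,v)$ consists of two legal moves.
\begin{itemize}
\item The opening move replaces $u,v$ by $u_0,u_1,v_0,v_1$, with the pairs $(u,u_0)$ and $(v,v_0)$. The only edges among the new tokens are $u_0v_0$ and $u_1v_1$. Their other neighbours are inherited from $u$ and $v$, respectively.
\item The closing move replaces the four tokens by non-adjacent tokens $u',v'$, with the pairs $(u_1,u')$ and $(v_0,v')$. The other neighbours are again inherited.
\end{itemize}
Between these moves the test is \emph{open}. During this time its four tokens must be kept, with the same edges among them. Its \emph{swap}, which exchanges $u_0$ with $u_1$ and $v_0$ with $v_1$, must remain an automorphism of the graph.

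\begin{definition}
A \emph{program} is a finite sequence of legal moves, some of which are paired into tests. A \emph{route} follows the relations of the successive moves, and may also \emph{jump} from $u_0$ to $u_1$ in an open test. An \emph{attack} is a set of tests in which jumping is forbidden. Its \emph{load} is the largest number of its tests that are open simultaneously.
\end{definition}

We measure programs by two parameters. Fix a sufficiently large absolute constant $c\ge16$ that is a power of two.

\begin{definition}
The \emph{width} of a configuration is its number of tokens. A configuration has \emph{height} $0$ if it has at most one token. It has height at most $h+1$ if it can be cut into intervals of height at most $h$, and its tokens can be given \emph{types} in $\{1,\dots,c\}$, so that the following holds: whether $u$ is adjacent to a token $v$ of a later interval depends only on $u$ and on the type of $v$. The width and height of a program are the maxima over its configurations.
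\end{definition}

Deleting tokens does not increase the height.

\begin{definition}
A \emph{merger of strength $a$} is a program that starts with a clique of inputs and ends with a clique of outputs, such that under every attack of load less than $a$ each input has a route to some output.

A \emph{separator} is a program whose tokens are divided into a $y$-side and a $z$-side, respected by all relations and swaps. It starts with a clique. At the end each side is a clique and there are no edges between the sides. It has \emph{strength $(a,a')$} if each $y$-input has a route to an output under every attack of load less than $a$, and each $z$-input has one under every attack of load less than $a'$.
\end{definition}

For example, a single test is a separator of strength $(1,\infty)$ or $(\infty,1)$, according to which side has to jump.

\subsection{Combining programs}

A program can be \emph{called} on a clique inside a larger configuration. We first add edges so that every input has all the outside neighbours of the other inputs. Every new token of the call then receives these outside neighbours. For a separator this is done for each side separately. A call may be \emph{paused} while we work on other tokens. Outside neighbourhoods are only inherited or united, so moves remain legal and swaps remain automorphisms. Restricting an attack to a call does not increase its load.

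The caller keeps its own tokens first in the order, followed by one interval for each unfinished call, in the order of their starting times. Inputs and outputs are handed over by relocating tokens one at a time. During a hand-over the interval of the call holds a part of its first or last configuration.

In every program below that makes calls, at most two of its direct calls are unfinished at once. Its own tokens form a bounded number of groups, each a clique whose members have the same neighbours outside the group. Let the type of a token be its group, or its call and side, and let each own token be a separate interval. This shows that \emph{the height of the caller exceeds the largest height of its calls by at most one}.

\begin{lemma}\label{collector}
For all $m,K\ge1$ there is a merger with $m$ inputs, $K$ outputs, strength $K$, width $m+O(K)$ and height at most $2$.
\end{lemma}

\begin{proof}
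Create tokens $o_1,\dots,o_K$ adjacent to all other tokens, and process the inputs one by one. Replace the current input by $K$ copies $p_1,\dots,p_K$. Open tests on all the pairs $(p_i,o_i)$, with $p_i$ on the jumping side. Then close all these tests, and join the two results of the $i$-th test into a new $o_i$.

The $K$ tests are open together, so an attack of load less than $K$ misses one of them. Hence the input reaches some $o_i$, and from there it continues without jumps.

Keep the tokens of each test, and then its two results, consecutive in the order. These intervals have at most four tokens, and all the missing edges lie inside them. So the height is at most $2$.
\end{proof}

We call these mergers \emph{collectors}. Our aim is a merger $M_K$ of strength $K$ with two inputs and \emph{one} output. We denote its width by $w(K)$ and its height by $h(K)$. Lemma~\ref{collector} provides $M_1$. Successive calls of $M_K$ reduce any clique to one token, with strength $K$.

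\subsection{A recursion for separators}

Let $\alpha,\beta\ge1$. Suppose we have a separator $P$ of strength $(\alpha,B)$, a separator $Q$ of strength $(A,\beta)$, mergers of strength $A$ for the $y$-side, and mergers of strength $B$ for the $z$-side. We define programs $S(i,j)$. The sizes of the cliques will be specified in each application.

The program $S(0,j)$ creates $y$-outputs that have no predecessors and are not adjacent to the $z$-side, and deletes the $y$-inputs. It passes the $z$-inputs to the output, copying them if more outputs are needed. For $i\ge1$, the program $S(i,0)$ is symmetric.

For $i,j\ge1$, the program $S(i,j)$ makes two copies $Y_1,Y_2$ of its $y$-input and two copies $Z_1,Z_2$ of its $z$-input. It then runs three phases.
\begin{enumerate}
\item Call $P$ on $(Y_1,Z_1)$. In every configuration of $P$ with an open test, pause and make an \emph{attempt}: call $S(i-1,j)$ on a fresh copy of $Y_2$ and on $Z_2$. The $z$-output of the attempt is the new $Z_2$. Its $y$-output is merged with the result of the earlier attempts, if there were any. When $P$ ends, its outputs are the new $Y_1,Z_1$, and the merged result replaces $Y_2$.
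\item Call $Q$ on $(Y_1,Z_2)$. In every configuration of $Q$ with an open test, pause and call $S(i,j-1)$ on $Y_2$ and a fresh copy of $Z_1$. The $y$-output of this attempt is the new $Y_2$, and the $z$-outputs of the attempts are merged as before. When $Q$ ends, its outputs are the new $Y_1,Z_2$, and the merged result replaces $Z_1$.
\item Merge $Y_1$ with $Y_2$, and merge $Z_1$ with $Z_2$.
\end{enumerate}

\begin{lemma}\label{grid}
The program $S(i,j)$ is a separator of strength $(\min(i\alpha,A),\min(j\beta,B))$. Its height exceeds the largest height of $P$, $Q$ and the mergers by at most $2$.
\end{lemma}

\begin{proof}
We use induction on $i+j$. The cases $i=0$ and $j=0$ are immediate.

After phase 1 there are no edges between $Y_1$ and $Z_1$. There are none between $Y_2$ and $Z_2$ either, because the $y$-output of an attempt is non-adjacent to the current $Z_2$, and hence to all its later versions. Phase 2 preserves this, and likewise removes the edges between $Y_1$ and $Z_2$ and between $Y_2$ and $Z_1$. Different cliques on the same side stay completely adjacent, so every merger is called on a clique. Thus $S(i,j)$ is a separator.

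Fix a $y$-input and an attack of load less than $\min(i\alpha,A)$. Suppose that the copy of this input in $Y_1$ has no route through $P$. Then in some configuration at least $\alpha$ attacked tests of $P$ are open. They stay open during the attempt made there, so the attack on that attempt has load less than $\min((i-1)\alpha,A)$. By induction the input has a route through the attempt, and this route continues through the mergers.

So the input reaches $Y_1$ or $Y_2$ at the end of phase 1. From $Y_1$ it passes through $Q$, since the load is less than $A$. From $Y_2$ it passes through every call of $S(i,j-1)$, by induction. It then passes through the last merger.

The argument for a $z$-input exchanges the roles of the phases. Both of its copies pass through phase 1, and at least one of them passes through phase 2.

For the height, note that the unfinished recursive calls form a chain. Let each of them, together with its non-recursive calls, be one interval. The height of such an interval exceeds that of the non-recursive calls by at most one. All later intervals belong to its recursive call, so adjacency to a token in them depends only on the side of that token. Using the sides as types costs one more level.
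\end{proof}

\subsection{Stronger mergers from weaker ones}

\begin{lemma}\label{step}
There is an absolute constant $C\ge1$ with the following property. Let $k$ and $b$ divide $K$, and let $M_k$ and $M_b$ be given. Then there are a merger $M_K$ and a separator of strength $(K,K)$ with $K$ inputs and $K$ outputs on each side. Both have height at most $\max(h(k),h(b))+C$ and width at most
\[
C\,\frac Kk\,W,\qquad\text{where}\quad W=w(k)+\frac Kb\bigl(K+w(b)\bigr).
\]
\end{lemma}

\begin{proof}
At first we allow one kind of illegal move. A \emph{fusion} joins two adjacent $y$-tokens. We call it like a merger; it has infinite strength and no tests. Lemma~\ref{grid} holds with the same proof for programs with fusions. The fusions will be removed in Step 3.

\medskip\noindent\emph{Step 1: strength $(k,b)$.}
Apply the recursion with single tokens as the cliques. Let $P$ and $Q$ be single tests, so $\alpha=\beta=1$. Use fusions on the $y$-side and $M_b$ on the $z$-side, so $A=\infty$ and $B=b$. Then $S_1=S(k,b)$ has strength $(k,b)$.

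The chain of recursive calls has length at most $k+b+1$. Each call holds $O(1)$ tokens apart from mergers, and at most one merger is unfinished. So $S_1$ has width $O(K)+w(b)$.

\medskip\noindent\emph{Step 2: strength $(k,K)$.}
Apply the recursion again. This time each $S(i,j)$ has one $y$-input, one $y$-output, one $z$-input and $K$ $z$-outputs. Use fusions on the $y$-side and collectors on the $z$-side.

Let $P$ be a single test. Then phase 1 makes exactly one attempt, after which $Z_1$ has one token and $Z_2$ has $K$ tokens. Let $Q$ reduce its $K$ $z$-inputs to one token by calls of $M_b$, and then call $S_1$. Every recursive call receives a single $z$-token, as required. Lemma~\ref{grid} applies with $\alpha=1$, $\beta=b$, $A=k$ and $B=K$. So $S_2=S(k,K/b)$ has strength $(k,K)$.

Every call in the chain holds $O(K+w(b))$ tokens, counting its non-recursive calls. At most $K/b$ of these calls are in phase 2, since each of them decreases $j$. Apart from these and the last two calls of the chain, there are at most $k$ calls. They are waiting in phase 1 and hold only $O(1)$ tokens each. Hence $S_2$ has width $O(\frac Kb(K+w(b)))$.

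\medskip\noindent\emph{Step 3: large inputs and no fusions.}
We build a separator with $K$ inputs and $K$ outputs on each side. Fuse the $y$-inputs into one token. For each $z$-input in turn, call $S_2$ on the current $y$-token and this input, and merge the $z$-output with the earlier ones by a collector. Finally, replace the $y$-token by $K$ copies. This program has strength $(k,K)$.

Now replace every fusion in the whole program by a call of $M_k$, placed at the end of the order. Denote the result by $S_3$. All its moves are legal. Under an attack of load less than $k$, each call of $M_k$ connects both inputs to the output, just as the fusion did. The $z$-side is unchanged. So $S_3$ still has strength $(k,K)$.

A fusion is a single move, so at most one of the new calls is unfinished at any time. Its tokens form the last interval and have the same outside neighbours. Thus $S_3$ has width $O(W)$ and height at most $\max(h(k),h(b))+O(1)$.

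\medskip\noindent\emph{Step 4: strength $(K,K)$.}
Put $\ell=K/k$. Apply the recursion a third time, with cliques of $K$ tokens and collectors on both sides. Let $P$ be $S_3$, and let $Q$ be $S_3$ with its sides exchanged. Here $\alpha=\beta=k$ and $A=B=K$, so $S_4=S(\ell,\ell)$ has strength $(K,K)$. The chain has length at most $2\ell+1$, so the width is $O(\ell W)$. This is the required separator.

\medskip\noindent\emph{Step 5: a single output.}
For $0\le j\le\ell$ we build a program $E_j$. It starts with a clique of $K$ tokens. It ends with a clique $X$ of $K$ tokens and a token $o$ that has no neighbours in $X$. Each input will have a route to $X$ under load less than $K$, and a route to $o$ under load less than $jk$.

The program $E_0$ just creates $o$. For $j\ge1$, the program $E_j$ makes two copies of its input and calls $S_4$ on them. This gives cliques $X$ and $X'$ with no edges between them. It then reduces $X'$ to one token by calls of $M_k$. In every configuration of this reduction with an open test, it pauses and calls $E_{j-1}$ on $X$. That call hands back first its single token and then the new $X$.

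The single tokens so obtained are non-adjacent to the tokens of the reduction and to all later versions of $X$. Hence they are also non-adjacent to each other. We join them as they appear, and finally join the result with the output of the reduction to obtain $o$.

Under load less than $K$, each input reaches $X'$ and every version of $X$. Suppose that the load is less than $jk$ and that the input has no route through the reduction. Then at some pause at least $k$ attacked tests of the reduction are open. The call of $E_{j-1}$ made there has load less than $(j-1)k$, and it provides a route to $o$.

Each recursive call holds $O(K)+w(k)$ tokens apart from $S_4$, and at most one call of $S_4$ is unfinished. So $E_\ell$ has width $O(\ell W)$. Its height is bounded as in Lemma~\ref{grid}, with one type instead of two sides. The merger $M_K$ applies a collector to its two inputs, calls $E_\ell$, and deletes $X$.

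Each of the five steps adds only a constant to the height.
\end{proof}

\begin{lemma}\label{program}
Let $d\ge2$ be an integer and $K=2^{d^3}$. There is a merger of strength $K$ with one input and one output, of width $K\cdot2^{O(d^2)}$ and height $O(d^2)$, in which every route from the input to the output has a jump.
\end{lemma}

\begin{proof}
Put $\ell=2^d$. For $t=1,\dots,d^2$ build $M_{\ell^t}$ by Lemma~\ref{step}, with $k=\ell^{t-1}$ and $b=\ell^{t'}$, where $t'=\max(0,t-d-1)$. The height is $O(t)$. The ratios $r_t=w(\ell^t)/\ell^t$ satisfy
\[
r_t\le C\bigl(r_{t-1}+\ell^{d+2}+\ell\, r_{t'}\bigr).
\]
It follows by induction that $r_t\le r_0\ell^{d+2}(3C)^t$. Indeed, each of the three terms in the brackets is at most $r_0\ell^{d+2}(3C)^{t-1}$. For the last term this is clear if $t'=0$, and otherwise it follows from $\ell\le(3C)^d$. So $M_K$ has width $K\cdot2^{O(d^2)}$. The same estimate applies to the separator of strength $(K,K)$ built with it.

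Start with one token, replace it by $2K$ copies, and call this separator. By \eqref{legal}, two routes without jumps that start on different sides stay adjacent. They cannot both reach the outputs. So the outputs of at least one side cannot be reached without jumps. Delete the other side, and reduce the remaining clique to one token by calls of $M_K$.
\end{proof}

\section{Building an automaton from a program}

A program may contain very many different graphs. The next lemma lets one small automaton handle all of them.

\begin{lemma}\label{automaton}
For $w\ge4$ and $h\ge1$ there is a 1UFA $\A$ over $\{0,1\}$ with $w(\log w)^{O(h)}$ states and the following properties.
\begin{enumerate}
\item The tokens of each configuration of width at most $w$ and height at most $h$ are represented by distinct states. The token of a one-token configuration is represented by a state $\iota$, which is the initial state and the only accepting state.
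\item For each legal move between such configurations, with relation $R$, there is a non-empty word that leads from the state of each token $u$ exactly to the states of the tokens $u'$ with $(u,u')\in R$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Labels.} Consider a configuration of width at most $w$ and height at most $h+1$, with its positions numbered from $1$. Unfolding the definition of height gives $h+1$ levels of nested intervals, the last level consisting of singletons. It also gives a type for each token on each level. Fix one such choice for each configuration.

The \emph{anchor} of an interval is its unique position divisible by the highest power of two. The \emph{label} of a token $u$ records three things for each level:
\begin{itemize}
\item the anchor of the interval of $u$;
\item the type of $u$;
\item the set of types of the neighbours of $u$ in later intervals with the same parent interval.
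\end{itemize}
The last anchor is the position of $u$. We write labels as binary strings of a fixed length $O(h\log w)$, level by level.

For any two strings of this length, find the first level on which their anchors differ. Call the strings \emph{adjacent} if, on this level, the set of the string with the smaller anchor contains the type of the other string. If all anchors agree, the strings are not adjacent. This relation is symmetric and irreflexive, and it agrees with the adjacency of tokens in every configuration.

Suppose that $a$ is the anchor of an interval and $2^\nu$ is the highest power of two dividing $a$. Then $a\pm2^\nu$ lie outside the interval, so $|a-p|<2^\nu$ for every position $p$ in it. A given position therefore has at most $2(\log w+1)$ possible anchors on each level, and $(\log w)^{O(h)}$ possible labels.

A \emph{link} is a pair of labels whose positions differ by at most $4$, or one of whose positions is at most $4$. There are $w(\log w)^{O(h)}$ links.

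\emph{The automaton.} A \emph{block} is a list of pairs of strings of the fixed length. Each pair is preceded by the letter $1$, and the list is terminated by the letter $0$. Between blocks, the state of $\A$ is a label. In state $\sigma$, on the first letter of a block, $\A$ guesses a link $(\sigma,\sigma')$. It then reads the block deterministically, and enters $\sigma'$ at its end provided that
\begin{itemize}
\item the pair $(\sigma,\sigma')$ is listed, and
\item every listed pair $(\tau,\tau')\ne(\sigma,\sigma')$ with $\tau=\sigma$ or $\tau\sim\sigma$ satisfies $\tau'\sim\sigma'$.
\end{itemize}
For a fixed link, these checks need the position inside the current pair and a bounded amount of further memory. This gives the bound on the number of states.

Consider two different runs from $\iota$ on a sequence of blocks. In the first block where their links differ, they start at the same label, so they end at adjacent labels. By the second check they are at adjacent labels after every later block. They cannot both end in $\iota$. Words that are not sequences of blocks are rejected, so $\A$ is unambiguous.

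\emph{Moves.} Split a legal move into three legal moves. The first brings the tokens to be removed to the front of the order. The second replaces them there by the inserted tokens. The third puts the inserted tokens in their places.

The two intermediate configurations have height at most $h+1$. To see this, make each front token an interval, make all other tokens one more interval, and let the type of a token be its set of neighbours in the front. Every pair in the three relations is a link. Represent each of the three moves by the block that lists its relation. By \eqref{legal}, every listed pair passes the checks.
\end{proof}

From now on $\A$ is the automaton of Lemma~\ref{automaton} for the width and height of the program of Lemma~\ref{program}. The swap of an open test is a legal move, so it is also represented by a word.

\begin{lemma}\label{pump}
There is a word $x_0\notin L(\A)$ with the following property. If a transition system with fewer than $2^K$ states has a run on $x_0$ from $p$ to $q$, then it has a run from $p$ to $q$ on some word of $L(\A)$.
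\end{lemma}

\begin{proof}
Concatenate the words for the moves of the program, inserting a sequence of swaps at each configuration. If $m$ tests are open there, every prefix of this sequence has a parity vector in $\{0,1\}^m$. Choose the sequence so that all $2^m$ vectors occur and the final vector is zero. This defines $x_0$. Each inserted sequence acts as the identity on the tokens, and there is no route without jumps, so $\A$ rejects $x_0$.

Consider a run of the transition system on $x_0$. At each configuration choose one prefix for every parity vector. The run is in the same state after more than $2^{m-K}$ of the chosen prefixes. Call an open test \emph{fixed} at this configuration if all these prefixes give it the same parity. Fewer than $K$ tests are fixed.

Attack the tests that are fixed at every configuration where they are open. This attack has load less than $K$, so some route leads from the input to the output.

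For each test $\theta$ in which this route jumps, choose a configuration where $\theta$ is open and not fixed. The route is on the tokens of $\theta$ for as long as $\theta$ is open, so different jumps get different configurations. At the chosen configuration take two prefixes that lead to the same state and give $\theta$ different parities. Delete the part of the word between them.

The shortened word still has a run from $p$ to $q$. At the configuration chosen for $\theta$, the remaining swaps exchange the tokens $u_0$ and $u_1$ of $\theta$. At the configurations that were not chosen, they act as the identity. So the route, with each jump made at the chosen configuration, gives an accepting run of $\A$.
\end{proof}

\section{The main result and its proof}

We use a standard fact about finite semigroups (see \cite{Pin}). If $e$ is an idempotent in the minimal ideal of a finite semigroup $S$, then $eSe$ is a group with identity $e$. Such an idempotent always exists.

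\begin{proof}[Proof of Theorem~\ref{main}]
Let $K=2^{d^3}$ and $s=2^{K/4}$. Take the disjoint union of all transition systems over $\{0,1\}$ with the state set $\{1,\dots,s\}$. For a word $v$, let $\rho(v)$ be the set of pairs of states connected by a run on $v$. Then $\rho$ maps concatenation to composition of relations.

A product of two of these systems has $s^2<2^K$ states. By Lemma~\ref{pump}, any two pairs of $\rho(x_0)$ therefore belong to a common $\rho(v)$ with $v\in L(\A)$.

Let $\#$ be the word for the identity move on the one-token configuration, formed by the block that lists only $(\iota,\iota)$. Let $S$ be the image of $(L(\A)\#)^+$ under $\rho$. Choose $e\in S$ as above, and choose $x'\in(L(\A)\#)^+$ with $\rho(x')=e$. Put
\[
N=s!,\qquad x=(x'x_0\#x')^N,\qquad R=\rho(x'x_0\#x').
\]
The word $x'$ is accepted, and $\iota$ is the only state that $\A$ reaches on it. No run from $\iota$ survives $x_0\#$, so $x$ is rejected. By the previous paragraph,
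\begin{equation}\label{two}
\text{any two pairs of $R$ belong to a common element of the group $eSe$.}
\end{equation}

We claim that $R^N\subseteq e$. Let $p_0,\dots,p_N$ be a path in $R$. It stays in one system, so $p_i=p_j$ for some $0\le i<j\le s$. Extend $p_i,\dots,p_j$ periodically to a path $(q_t)_{t\in\mathbb Z}$ in $R$. Then $q_i=p_i$, and $q_0=q_N$ because $j-i$ divides $N$.

If $g\in eSe$ contains $(q_t,q_{t+1})$, then its group inverse $g^{-1}$ contains $(q_{t+1},q_t)$. Indeed, by continuing round the cycle we find $f\in eSe$ containing $(q_{t+1},q_t)$. We have $(gf)^m=e$ for some $m\ge1$, and $g^{-1}=f(gf)^{m-1}$ contains the required pair. In particular, $(q_i,q_i)\in e$.

For $0\le t<N$, use \eqref{two} to choose $g_t\in eSe$ containing both $(p_t,p_{t+1})$ and $(q_t,q_{t+1})$. Then
\begin{align*}
(p_{t+1},q_{t+1})\in e&\ \Longrightarrow\ (p_t,q_t)\in g_t\,e\,g_t^{-1}=e,\\
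(q_t,p_t)\in e&\ \Longrightarrow\ (q_{t+1},p_{t+1})\in g_t^{-1}\,e\,g_t=e.
\end{align*}
Starting from index $i$, the first implication gives $(p_0,q_0)\in e$, and the second gives $(q_N,p_N)\in e$. Hence $(p_0,p_N)\in e$, as claimed.

We have shown that $\rho(x)\subseteq\rho(x')$. Consider a swNFA with at most $s$ states. Its right-moving transitions form a transition system, and its left-moving transitions, reversed, form another. So every sweep over $x$ can be replaced by a sweep over $x'$ with the same first and last states. If the swNFA accepts $x$, it accepts $x'$.

It remains to count the states of $\A$. The program has width $w=K\cdot2^{O(d^2)}$ and height $O(d^2)$, and $\log w=O(d^3)$. By Lemma~\ref{automaton}, the automaton $\A$ has at most $2^{d^3+C'd^2\log d}$ states for some constant $C'$. Given $n$, take the largest $d$ for which this bound is at most $n$, and let $\A_n=\A$. Then $d^3\le\log n\le d^3+O(d^2\log d)$. Therefore
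\[
\log s=K/4\ge n\cdot2^{-O((\log n)^{2/3}\log\log n)}.\qedhere
\]
\end{proof}

\section{Conclusion and further directions}

Over two letters, complementing an $n$-state 1UFA costs $2^{n^{1-o(1)}}$ states in the worst case, whether the result must be a 1UFA, a 1NFA or a swNFA. The same two words fool all smaller automata. So the complement in our example cannot be obtained from their languages by any number of unions and intersections either.

We have not proved a bound of the form $2^{\Omega(n)}$. Every application of Lemma~\ref{step} loses a constant factor in the width, and the labels lose a further subpolynomial factor. It would be interesting to know whether a non-deterministic complement can really need $2^{\Omega(n)}$ states.

Our proof also does not apply to non-deterministic automata that may turn inside the word. We do not know whether they can complement every 1UFA with polynomially many states.

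\begin{thebibliography}{99}

\bibitem{ABLV} M.~Arenas, O.~Broadrick, V.~Liew and G.~Van den Broeck. d-DNNF is not polynomially closed under negation. arXiv:2612.32138, 2026.

\bibitem{Col} T.~Colcombet. Unambiguity in automata theory. In \emph{DCFS 2015}, LNCS 9118, pages 3--18.

\bibitem{Cze} W.~Czerwi\'nski, M.~D\k{e}bski, T.~Gogasz, G.~Hoi, S.~Jain, M.~Skrzypczak, F.~Stephan and C.~Tan. Languages given by finite automata over the unary alphabet. In \emph{FSTTCS 2023}. arXiv:2302.06435.

\bibitem{GKY} M.~G\"o\"os, S.~Kiefer and W.~Yuan. Lower bounds for unambiguous automata via communication complexity. In \emph{ICALP 2022}. arXiv:2109.09155.

\bibitem{IK} E.~Indzhev and S.~Kiefer. On complementing unambiguous automata and graphs with many cliques and cocliques. \emph{Inf. Process. Lett.}, 177, 2022. arXiv:2105.07470.

\bibitem{Kap} C.~Kapoutsis. Small sweeping 2NFAs are not closed under complement. In \emph{ICALP 2006}, LNCS 4051, pages 144--156.

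\bibitem{OAI} OpenAI. An exponential state lower bound for two-way nondeterministic complementation. Preprint, github.com/openai/math, 2026.

\bibitem{Pab} C.~Pabbaraju. Optimal unambiguous DNFs and Alon-Saks-Seymour. arXiv:2608.02533, 2026.

\bibitem{Pin} J.-\'E.~Pin. \emph{Varieties of Formal Languages}. Plenum, 1986.

\bibitem{Ras} M.~Raskin. A superpolynomial lower bound for the size of non-deterministic complement of an unambiguous automaton. In \emph{ICALP 2018}, pages 138:1--138:11. arXiv:1711.03993.

\bibitem{Sip} M.~Sipser. Lower bounds on the size of sweeping automata. \emph{J. Comput. Syst. Sci.}, 21(2):195--202, 1980.

\bibitem{Yan} M.~Yannakakis. Expressing combinatorial optimization problems by linear programs. \emph{J. Comput. Syst. Sci.}, 43(3):441--466, 1991.

\end{thebibliography}

\end{document}
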